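\documentclass[a4paper,11pt]{amsart}

\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{teo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem*{introA}{Theorem \ref{main}}
\newtheorem*{introB}{Theorem \ref{lattice}}
\newtheorem*{introC}{Theorem \ref{inequality}}
\theoremstyle{definition}
\newtheorem{nada}[prop]{}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}

\title{An Integral Restriction on the Homotopy Types of Smooth Algebraic Varieties}
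\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14F35, 14C30, 32S35, 55P62.}
\keywords{Mixed Hodge theory, homotopy type, smooth algebraic variety, logarithmic form, Orlik--Solomon algebra, constructible complex}

\begin{document}

\begin{abstract}
We construct simply connected finite complexes which have the rational homotopy type and the integral homology groups of a smooth affine variety, but are not homotopy equivalent to any smooth complex algebraic variety. Hence no condition on the rational homotopy type, such as those given by Morgan's theory \cite{Mo}, characterizes the homotopy types of simply connected smooth varieties. The new obstruction occurs at every prime.
\end{abstract}

\maketitle

\section{Introduction}

The mixed Hodge theory of Deligne \cite{DeHII} was extended by Morgan \cite{Mo} to the rational homotopy type of smooth complex algebraic varieties. This showed that some finite complexes, even simply connected ones, are not homotopy equivalent to any such variety, and it left open the problem of deciding which ones are. Many further restrictions have been found since, for smooth or for smooth projective varieties, in terms of the fundamental group and its local systems (see for example \cite{Ar}, \cite{KaMi}, \cite{KPT}, \cite{DPS}, \cite{BW}). These are empty for simply connected spaces. As far as we know, all the restrictions known for simply connected smooth varieties, of unspecified dimension and not necessarily compact, depend only on the rational homotopy type.

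There is a structural reason for this. In the homotopy category of mixed Hodge complexes every object is determined by its cohomology (\cite{Be}, \cite{CG}), and the multiplicative version of the theory adds a rational model. The integers enter only through a lattice, and the axioms allow this lattice to be arbitrary. One may therefore hope that a simply connected finite complex is homotopy equivalent to a smooth variety as soon as this is so rationally. The realization problem would then be a problem of rational homotopy theory.

In this paper we show that this is false. We consider an unknown smooth variety $W$ with a prescribed rational cohomology ring, and we prove that the lattice in $H^2(W,\QQ)$ has a special form. Two difficulties have to be met.

The first is to extract geometry from the cohomology ring when $H^1(W,\QQ)=0$. We use the Orlik--Solomon algebra of a hyperplane arrangement with its degree one part removed. For a suitable arrangement, this ring admits only one mixed Hodge structure satisfying Deligne's bounds, and all the cohomology of $W$ must consist of logarithmic forms. The idea of forcing a Hodge structure by means of the cup product is due to Voisin and Deligne \cite{Vo}. We then recover the missing classes of degree one as rational forms with poles inside $W$. The argument of Castelnuovo and de Franchis (see \cite{Ba} and \cite{Ar} for the logarithmic case) converts them into a rational map from $W$ to a product of two punctured lines.

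The second difficulty is to control the fibres of this map. It is neither proper nor everywhere defined, and the dimension of $W$ is unknown. In general the cohomology of the fibres of such a map can be cancelled by degenerate fibres, as happens for polynomial functions on affine space. We prove an inequality which limits this cancellation, for coefficients in any field. It shows that the general fibre has no cohomology other than that already visible in the ring.

\medskip

We now state the results. Varieties are separated and of finite type over $\CC$, and carry the analytic topology. In Section \ref{algebra} we define a simply connected smooth affine variety $Y$ of dimension $8$ with torsion-free homology, and a primitive class $\xi\in H_2(Y,\ZZ)=\pi_2(Y)$. For $m\geq1$ let
$$X_m=(Y\vee S^2)\cup_{\xi-m[S^2]}e^3$$
be the space obtained by making $\xi$ divisible by $m$. We prove:

\begin{introA}
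Let $m\geq 2$. The space $X_m$ has the homotopy type of a formal simply connected finite complex. Its homology groups are isomorphic to those of $Y$, and the inclusion $Y\to X_m$ is an equivalence after inverting $m$. No smooth complex algebraic variety has the integral cohomology ring of $X_m$. In particular, $X_m$ is not homotopy equivalent to a smooth variety.

If $m$ does not divide $64$, no smooth variety has this cohomology ring even modulo torsion.
\end{introA}

Note that $H^*(X_m,\ZZ)$ is a ring in the category of graded polarizable integral mixed Hodge structures, and that the minimal model of $X_m$ carries a compatible mixed Hodge structure coming from a smooth variety. Since formal spaces have positive weights, the theorem also gives a negative answer to the second question in Problem 5.13 of \cite{GKW}, which asks whether every simply connected finite complex with positive weights is homotopy equivalent to an algebraically elliptic manifold.

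Theorem \ref{main} follows from a rigidity property. The space $H^2(Y,\QQ)$ contains a distinguished tensor product $P\otimes P'$, although its factors do not occur in the cohomology of $Y$.

\begin{introB}
Let $W$ be a smooth variety with an isomorphism of graded rings $H^*(W,\QQ)\cong H^*(Y,\QQ)$, and let $\Lambda\subset P\otimes P'$ be the lattice of those classes which are integral on $W$. There are lattices $L\subset P$ and $L'\subset P'$ such that
$$L\otimes L'\subset\Lambda\subset\tfrac18\,L\otimes L'.$$
If $H^*(W,\ZZ)$ is torsion-free then $\Lambda=L\otimes L'$.
\end{introB}

Lastly we state the inequality used to control the fibres. Denote by $b(Z;\kk)$ the sum of the Betti numbers of $Z$ with coefficients in a field $\kk$. Let $n$ and $e$ be positive integers with $4e\leq n-1$, and let $\Delta\subset\PP^1\times\PP^1$ be a union of $n+1$ lines from each ruling.

\begin{introC}
Let $W$ be a smooth connected variety and $f:W\dashrightarrow\PP^1\times\PP^1$ a dominant rational map. Assume that the image of a resolution $\wt f$ of $f$ meets $\Delta$ in at most $e^2$ points. Then the general fibre $F$ of $\wt f$ is contained in the domain of $f$, and for every field $\kk$,
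$$b(W;\kk)\geq\big((n-1)^2-9en\big)\,b(F;\kk).$$
\end{introC}

\section{Truncated Orlik--Solomon Algebras}\label{algebra}

We define the variety $Y$ and the spaces $X_m$. We then show that the degree one part of the Orlik--Solomon algebra can be recovered from any realization of its truncation by differential forms.

\subsection{The examples}

\begin{nada}\label{OS}
For $\ell\geq2$ let
$$U(\ell)=\{(x,y)\in\CC^2\,;\ x,y\notin\{1,\dots,\ell\},\ x\neq y\}.$$
By the theorems of Brieskorn and Orlik--Solomon (see \cite{OT}, Chapters 3 and 5), the ring $H^*(U(\ell),\ZZ)$ is torsion-free and is isomorphic to the ring generated by the forms
$$\alpha_i=\tfrac1{2\pi\sqrt{-1}}\,d\log(x-i),\qquad \beta_i=\tfrac1{2\pi\sqrt{-1}}\,d\log(y-i),\qquad \delta=\tfrac1{2\pi\sqrt{-1}}\,d\log(x-y),$$
where $1\leq i\leq\ell$. These are a basis in degree one, and they satisfy
\begin{equation}\label{relations}
\alpha_i\alpha_l=0,\qquad\beta_i\beta_l=0,\qquad\alpha_i\beta_i+\delta(\alpha_i-\beta_i)=0.
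\end{equation}
A basis in degree two is given by the products $\alpha_i\beta_l$ together with either the $\delta\alpha_i$ or the $\delta\beta_i$. The Poincar\'e polynomial is $(1+\ell t)(1+(\ell+1)t)$.
\end{nada}

\begin{nada}\label{notation}
Fix $n=10^9$ and let
$$U=U(n)\times U(2)\times U(2)\times U(2)\subset\CC^8.$$
Denote by $A_j$ the rational cohomology ring of the $j$-th factor, and by $V_j$ its part of degree one. Let
$$E=H^*(U,\QQ)=A_1\otimes A_2\otimes A_3\otimes A_4,\qquad V=E^1=\bigoplus V_j,\qquad E'=A_2\otimes A_3\otimes A_4.$$
The algebra $E'$ has dimension $12^3=1728$ and Euler characteristic $2^3=8$. We have
$$\dim V=2n+16,\qquad\dim E=1728(n+1)(n+2).$$
The \textit{truncation} of $E$ is the subalgebra
$$R=\QQ\oplus R^+,\qquad R^+=\bigoplus_{k\geq2}E^k.$$
Denote by $P$ and $P'$ the subspaces of $V_1$ spanned by the $\alpha_i$ and by the $\beta_i$ respectively. The product identifies $P\otimes P'$ with a subspace of $R^2$. Denote by $a_j\in R^2$ the class $\alpha_1\beta_1$ of the $j$-th factor. Then $a_j^2=0$ and $a_1a_2a_3a_4\neq0$, and no nonzero element of $V$ is annihilated by all the $a_j$. A subscript $\CC$ will denote extension of scalars.
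\end{nada}

The variety $U$ is the complement of $2n+16$ hyperplanes. On each of them choose a point which lies on none of the others. Let $Y$ be obtained from $\CC^8$ by blowing up these points and removing the strict transforms of the hyperplanes. This is an affine modification in the sense of \cite{KZ}.

\begin{lem}\label{Y}
The variety $Y$ is smooth, affine and simply connected. The restriction map $H^k(Y,\ZZ)\to H^k(U,\ZZ)$ is an isomorphism for all $k\neq1$. In particular $H^*(Y,\QQ)=R$.
\end{lem}
\begin{proof}
Near a chosen point, the morphism $Y\to\CC^8$ is a standard affine chart of the blow-up. Elsewhere it is the inclusion of the complement of a divisor. Hence it is an affine morphism, and $Y$ is affine.

The complement $Y\setminus U$ is a disjoint union of copies of $\CC^7$, one for each hyperplane, and a meridian of such a copy is a meridian of the corresponding hyperplane. Since the meridians normally generate $\pi_1(U)$, we have $\pi_1(Y)=1$. By the Thom isomorphism $H^*(Y,U;\ZZ)$ is concentrated in degree two, and the residue map $H^1(U,\ZZ)\to H^2(Y,U;\ZZ)=\ZZ^{2n+16}$ is an isomorphism.
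\end{proof}

\begin{defi}\label{Xm}
The bases of \ref{OS} and the K\"unneth formula give a basis of $H^2(Y,\ZZ)$ containing $a_1$. Let $\xi\in H_2(Y,\ZZ)=\pi_2(Y)$ be the element of the dual basis corresponding to $a_1$. For $m\geq1$, denote by $X_m$ the space obtained by attaching a $3$-cell to $Y\vee S^2$ along the class $\xi-m[S^2]$.
\end{defi}

\subsection{Realizations by differential forms}

Let $\KK$ be a finitely generated field extension of $\CC$, and let $\Omega^*_\KK$ be the exterior algebra of the $\KK$-vector space $\Omega^1_{\KK/\CC}$.

\begin{lem}\label{division}
Let $\sigma_1,\dots,\sigma_4\in\Omega^2_\KK$ satisfy $\sigma_j^2=0$ for all $j$, and $\sigma_1\sigma_2\sigma_3\sigma_4\neq0$.
\begin{enumerate}[(1)]
\item A form of degree at most $3$ which is annihilated by all the $\sigma_j$ is zero.
\item A form of degree at most $2$ which is annihilated by all the $\sigma_i\sigma_j$ is zero.
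\item Let $\omega_1,\dots,\omega_4\in\Omega^3_\KK$ satisfy $\omega_j\sigma_j=0$ and $\omega_i\sigma_j=\omega_j\sigma_i$ for all $i,j$. There is a unique $\theta\in\Omega^1_\KK$ such that $\omega_j=\theta\sigma_j$ for all $j$.
\end{enumerate}
\end{lem}
\begin{proof}
Since $\sigma_j^2=0$, the form $\sigma_j$ is the product of the two vectors of a basis of a plane $\Pi_j$. The four planes are independent. Complete these eight vectors to a basis of $\Omega^1_\KK$, and expand all forms in monomials. A form is annihilated by $\sigma_j$ if and only if each of its monomials has a factor in $\Pi_j$. In the situation of (1) each monomial has a factor in each of the four planes. Likewise, in the situation of (2) it has factors in at least three of them. This proves (1) and (2).

To prove (3), write $\omega_i=\theta_i\sigma_i+\omega_i'$, where no monomial of $\omega'_i$ is divisible by $\sigma_i$. For $j\neq i$ the form $\omega'_i\sigma_j=(\omega_j-\theta_i\sigma_j)\sigma_i$ is divisible by $\sigma_i$ and has no monomial divisible by $\sigma_i$, so it vanishes. Also $\omega'_i\sigma_i=0$. By (1) we have $\omega'_i=0$. It follows that $(\theta_i-\theta_j)\sigma_i\sigma_j=0$, that is, $\theta_i-\theta_j\in\Pi_i+\Pi_j$. Hence the component of $\theta_i$ in $\Pi_l$ is independent of $i\neq l$, and the components outside the four planes are independent of $i$. Let $\theta$ be the form with these components. Uniqueness follows from (1).
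\end{proof}

\begin{prop}\label{extension}
Every injective morphism of graded $\CC$-algebras $\iota:R_\CC\to\Omega^*_\KK$ extends uniquely to a morphism of graded algebras $\theta:E_\CC\to\Omega^*_\KK$, and $\theta$ is injective. If the image of $\iota$ consists of closed forms, so does the image of $\theta$.
\end{prop}
\begin{proof}
Let $\sigma_j=\iota(a_j)$. By Lemma \ref{division}.(3), for every $v\in V_\CC$ there is a unique form $\theta(v)$ such that $\theta(v)\sigma_j=\iota(va_j)$ for all $j$. It depends linearly on $v$ and vanishes only for $v=0$.

Let $a\in R^2_\CC$. The $3$-form $\theta(v)\iota(a)-\iota(va)$ is annihilated by all the $\sigma_j$, so it is zero. Let $w\in V_\CC$. Since
$$\theta(v)\theta(w)\sigma_i\sigma_j=\iota(va_i)\iota(wa_j)=\iota(vw)\sigma_i\sigma_j,$$
Lemma \ref{division}.(2) gives $\theta(v)\theta(w)=\iota(vw)$. Grouping the factors in twos and threes we obtain $\theta(v_1)\cdots\theta(v_k)=\iota(v_1\cdots v_k)$ for all $k\geq2$. Since $E$ is generated by $V$, this proves the first assertion. If the image of $\iota$ consists of closed forms then $d\theta(v)\cdot\sigma_j=0$ for all $j$, and hence $d\theta(v)=0$.
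\end{proof}

\begin{defi}
An injective morphism of graded algebras $\theta:E_\CC\to\Omega^*_\KK$ has \textit{separated variables} if there are algebraically independent elements $x_1,y_1,\dots,x_4,y_4$ of $\KK$ such that $\theta(V_j)\subset\Omega^1_{\KK_j}$ for all $j$, where $\KK_j=\CC(x_j,y_j)$.
\end{defi}

\begin{lem}\label{multipliers}
Assume that $\theta$ has separated variables. If $\eta\in\Omega^1_\KK$ satisfies $\eta\cdot\theta(R^+)\subset\theta(E_\CC)$, then $\eta\in\theta(V_\CC)$.
\end{lem}
\begin{proof}
Let $\Pi_j=\KK\,dx_j+\KK\,dy_j$. Since $E^9=0$, the form $\eta$ annihilates $\theta(a_1a_2a_3a_4)$. Hence $\eta=\eta_1+\dots+\eta_4$ with $\eta_j\in\Pi_j$. We show that $\eta_1\in\theta(V_{1,\CC})$. The other indices are treated in the same way.

Write $\theta(A_2^2A_3^2A_4^2)_\CC=M\cdot dx_2dy_2\cdots dx_4dy_4$, where $M$ is a nonzero finite-dimensional $\CC$-subspace of $\KK'=\CC(x_2,y_2,\dots,x_4,y_4)$. Multiply this space of forms by $\eta$ and compare degrees with respect to the four planes $\Pi_j$. We obtain
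\begin{equation}\label{inclusion}
M\eta_1\subset M\cdot\theta(V_{1,\CC}),
\end{equation}
where the right-hand side denotes the span of the products. Let $h$ be the coefficient of $dx_1$ or of $dy_1$ in $\eta_1$. By \eqref{inclusion}, $h$ lies in $\KK_1\KK'$, and multiplication by $h$ preserves the finite-dimensional $\KK_1$-vector space spanned by $M$. Hence $h$ is algebraic over $\KK_1$. Since $\KK_1\KK'$ is purely transcendental over $\KK_1$, we have $h\in\KK_1$. Therefore \eqref{inclusion} is an inclusion in $\KK'\otimes_\CC\Omega^1_{\KK_1}$, and it gives $\eta_1\in\theta(V_{1,\CC})$.
\end{proof}

\subsection{Gradings}

The following lemma is the reason for removing the diagonal in the definition of $U(\ell)$.

\begin{lem}\label{derivations}
Every derivation $D$ of degree zero of $E_\CC$ acts on each $V_{j,\CC}$ by a scalar.
\end{lem}
\begin{proof}
Let $\alpha_i,\beta_i,\delta$ be the generators of the $j$-th factor and let $I$ be the span of the $\alpha_i$. By \ref{OS}, the product induces an injective map $(V_\CC/I)\otimes I\to E^2_\CC$. For $i\neq l$ we have $(D\alpha_i)\alpha_l-(D\alpha_l)\alpha_i=0$, and hence $D\alpha_i\in I$. The same argument applies to the $\beta_i$. Write
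$$D\alpha_i=\sum_l p_{li}\alpha_l,\qquad D\beta_i=\sum_l q_{li}\beta_l,\qquad D\delta=c\delta+\sum_l s_l\alpha_l+\sum_l t_l\beta_l+z,$$
where $z$ belongs to the other three factors. Apply $D$ to the last relation of \eqref{relations} and substitute $\delta\beta_l=\delta\alpha_l+\alpha_l\beta_l$. The terms involving the other factors give $z=0$, and the coefficient of $\delta\alpha_l$ gives $p_{li}=q_{li}$. There remains
$$\sum_l(p_{li}-s_l)\alpha_l\beta_i+\sum_l(p_{li}-t_l)\alpha_i\beta_l-\sum_lp_{li}\alpha_l\beta_l-c\,\alpha_i\beta_i=0.$$
For $l\neq i$ this gives $p_{li}=0$, and then $s_l=t_l=0$. Since $i$ takes at least two values, all the $s_l$ and $t_l$ vanish. The coefficient of $\alpha_i\beta_i$ now gives $p_{ii}=c$.
\end{proof}

\begin{cor}\label{torus}
Every algebraic action of a torus on the graded algebra $R_\CC$ is the restriction of an action on $E_\CC$ in which the torus acts on each $V_{j,\CC}$ by a character.
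\end{cor}
\begin{proof}
The realization $\theta_0:E_\CC\to\Omega^*_{\CC(U)}$ given by \ref{OS} has separated variables. Let $g$ be an automorphism of $R_\CC$, and let $\theta$ be the extension of $\theta_0\circ g$ given by Proposition \ref{extension}. For $v\in V_\CC$ we have $\theta(v)\theta_0(R_\CC^+)=\theta(vR_\CC^+)\subset\theta_0(E_\CC)$. By Lemma \ref{multipliers}, $\theta(v)\in\theta_0(V_\CC)$. Hence $g$ extends to the automorphism $\theta_0^{-1}\theta$ of $E_\CC$.

It follows that $V_\CC$, embedded in $\Hom(R^2_\CC,R^3_\CC)$ by multiplication, is stable under conjugation by $g$, and that conjugation is the extended action. Thus an algebraic action on $R_\CC$ extends to an algebraic action on $E_\CC$. It remains to apply Lemma \ref{derivations} to the Lie algebra of the torus.
\end{proof}

\section{Betti Numbers of Varieties over a Product of Curves}

In this section we bound the cohomology of the general fibre of a rational map by that of its source. We fix a field $\kk$. By a complex we mean a bounded complex of sheaves of $\kk$-vector spaces with algebraically constructible cohomology, and we refer to \cite{Di} for the standard facts on these. For a complex $K$ on $Z$ let
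$$b(Z,K)=\sum_i\dim H^i(Z,K).$$
If $Z$ is irreducible, the \textit{rank} of $K$ is the total dimension of the cohomology of its general stalk. We will use generic base change: for every morphism $\varphi$, proper or not, the stalk of $R\varphi_*K$ at a general point is the cohomology of the fibre with coefficients in $K$.

\subsection{Complexes on affine curves}

Let $K$ be a complex on a smooth curve $C$. For $p\in C$, denote by $v_p(K)$ the total dimension of the cohomology of the vanishing cycles of $K$ at $p$. Let $v(K)=\sum_p v_p(K)$. The following estimate is a standard consequence of Artin's vanishing theorem.

\begin{lem}\label{curves}
Let $C$ be a smooth connected affine curve and $K$ a complex of rank $r$ on $C$. Then
$$-\chi(C)\,r+v(K)\ \leq\ b(C,K)\ \leq\ (2-\chi(C))\,r+v(K).$$
\end{lem}
\begin{proof}
Assume first that $K$ is perverse. Then $H^i(C,K)=0$ unless $i\in\{-1,0\}$, and additivity of the Euler characteristic gives
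$$\dim H^0(C,K)-\dim H^{-1}(C,K)=-\chi(C)\,r+v(K).$$
The sheaf $\mathcal H^{-1}K$ has no sections with finite support, so $\dim H^{-1}(C,K)\leq r$. Both inequalities follow.

In general, the spectral sequence $H^i(C,{}^p\mathcal H^jK)\Rightarrow H^{i+j}(C,K)$ has two adjacent columns and degenerates. Hence $b(C,K)$ is the sum of the numbers $b(C,{}^p\mathcal H^jK)$. The rank and $v$ are additive in the same way, the latter by the exactness of vanishing cycles for the perverse $t$-structure.
\end{proof}

\subsection{Classes vanishing near a curve}

\begin{nada}\label{grid}
For the rest of this section, $n$ and $e$ are any positive integers such that $4e\leq n-1$. Let $Q=\PP^1\times\PP^1$, with projections $x$ and $y$. Let $S_0,T_0\subset\PP^1$ be sets of $n+1$ points, and let
$$\Delta=x^{-1}(S_0)\cup y^{-1}(T_0).$$
\end{nada}

The bound in the next result does not depend on the singularities of the complex.

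\begin{prop}\label{kernel}
Let $\Gamma\subset Q$ be a reduced curve of bidegree $(e,e)$. Let $j:Q^\circ\to Q$ be the inclusion of the complement of $\Delta\cup\Gamma$, and let $K$ be a complex of rank $r$ on $Q^\circ$. Then the kernel of the restriction map
$$H^*(Q^\circ,K)=H^*(Q,Rj_*K)\lra H^*(\Gamma,Rj_*K|_\Gamma)$$
has dimension at least $((n-1)^2-9en)\,r$.
\end{prop}
\begin{proof}
Choose an algebraic Whitney stratification of $Q^\circ$ adapted to $K$, and let $D_a$ be its one-dimensional strata. If a smooth curve meets $D_a$ transversally at $p$, the number $v_p$ of the restriction of $K$ to that curve depends only on $a$. Denote it by $\mu_a$, and let
$$v_x=\sum_a\mu_a\deg(x|_{D_a}),\qquad v_y=\sum_a\mu_a\deg(y|_{D_a}).$$

We first bound the source from below. A general fibre $C$ of $x:Q^\circ\to\PP^1\setminus S_0$ is a projective line with at least $n+1$ points removed. By Lemma \ref{curves} we have $b(C,K)\geq(n-1)r+v_x$. Since $b(C,K)$ is the rank of $Rx_*K$, the same lemma on $\PP^1\setminus S_0$ gives $b(Q^\circ,K)\geq(n-1)\,b(C,K)$. Averaging with the analogous inequality for $y$, we obtain
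\begin{equation}\label{lower}
b(Q^\circ,K)\geq(n-1)^2r+\tfrac12(n-1)(v_x+v_y).
\end{equation}

We next bound the target from above. Let $\Gamma'$ be a general curve of bidegree $(e,e)$. It meets $\Gamma$ transversally in a set $B$ of $2e^2$ points. These are smooth points of $\Delta\cup\Gamma$, and they lie outside the closures of the $D_a$. Let $\wt Q$ be the blow-up of $Q$ at $B$, let $\wt\jmath:Q^\circ\to\wt Q$ be the inclusion, and let $\varphi:\wt Q\to\PP^1$ be the pencil spanned by $\Gamma$ and $\Gamma'$, with $\varphi^{-1}(0)\cong\Gamma$.

A general member $\Gamma_t$ of the pencil is smooth of genus $(e-1)^2$ and is transversal to the stratification. The curve $\Gamma_t\cap Q^\circ$ has at most $2e^2+2e(n+1)$ punctures. By Lemma \ref{curves},
$$b(\Gamma_t\cap Q^\circ,K)\leq\big(4e^2+2e(n+1)\big)r+e(v_x+v_y).$$
Consider the complexes $N=Rj_*K|_\Gamma$ and $\wt N=R\wt\jmath_*K|_{\varphi^{-1}(0)}$ on $\Gamma$. By proper base change, $H^*(\Gamma,\wt N)$ is the cohomology of a small punctured disc around $0$ with coefficients in $R(\varphi|_{Q^\circ})_*K$. Hence
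$$b(\Gamma,\wt N)\leq2\,b(\Gamma_t\cap Q^\circ,K).$$
The complexes $N$ and $\wt N$ agree on $\Gamma\setminus B$. At a point of $B$, their stalks are the cohomology of a circle and of a $2$-torus respectively, with coefficients in a locally constant complex of rank $r$. These stalks have dimension at most $2r$ and $4r$. Comparing both complexes with their common cohomology with compact supports on $\Gamma\setminus B$, we get $b(\Gamma,N)\leq b(\Gamma,\wt N)+12e^2r$. Therefore
\begin{equation}\label{upper}
b(\Gamma,N)\leq\big(20e^2+4e(n+1)\big)r+2e(v_x+v_y).
\end{equation}
Since $4e\leq n-1$, we have $2e\leq\frac12(n-1)$ and $20e^2+4e(n+1)\leq9en$. The result follows by subtracting \eqref{upper} from \eqref{lower}.
\end{proof}

\subsection{Rational maps}

Let $W$ be a smooth connected variety and $f:W\dashrightarrow Q$ a dominant rational map. By \cite{Hi} there is a composition $\pi:\wt W\to W$ of blow-ups with smooth centres, which is an isomorphism over the domain of $f$, such that $\wt f=f\pi$ is a morphism. We call $\wt f$ a \textit{resolution} of $f$. By Corollaire 5.1 of \cite{Ve}, it is a locally trivial topological fibration over a dense Zariski open subset of $Q$.

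\begin{teo}\label{inequality}
With the notations of \ref{grid}, let $W$ be a smooth connected variety and $f:W\dashrightarrow Q$ a dominant rational map. Assume that the image of a resolution $\wt f$ of $f$ meets $\Delta$ in at most $e^2$ points. Then the general fibre $F$ of $\wt f$ is contained in the domain of $f$, and for every field $\kk$,
$$b(W;\kk)\geq\big((n-1)^2-9en\big)\,b(F;\kk).$$
\end{teo}
\begin{proof}
Let $\Sigma=\wt f(\wt W)\cap\Delta$. Since $|\Sigma|<(e+1)^2$, some curve of bidegree $(e,e)$ contains $\Sigma$. Taking its support and adding general lines of the rulings, we obtain a reduced curve $\Gamma\supset\Sigma$ of bidegree $(e,e)$. Let $Q^\circ=Q\setminus(\Delta\cup\Gamma)$ and
$$W^\circ=\wt f^{-1}(Q^\circ)=\wt f^{-1}(Q\setminus\Gamma).$$

We first show that for every morphism $\nu:\PP^1\to\wt W$ such that $\wt f\nu$ is not constant, the image of $\wt f\nu$ lies in $\Gamma$. Let $d$ be the larger of the degrees of $x\wt f\nu$ and $y\wt f\nu$, say the first. By the Riemann--Hurwitz formula, at least $(n+1)d-(2d-2)$ points of $\PP^1$ lie over $S_0$. All of them are mapped to $\Sigma\subset\Gamma$. If the image were not contained in $\Gamma$, the inverse image of $\Gamma$ would be a divisor of degree at most $2ed$. This would give $(n-1)d+2\leq2ed$, which is false.

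Let $w$ be a point of indeterminacy of $f$. Since $W$ is normal, $\wt f$ is not constant on $\pi^{-1}(w)$. Since $\pi$ is a composition of blow-ups with smooth centres, any two points of $\pi^{-1}(w)$ are joined by a chain of complete rational curves. Hence $\wt f(\pi^{-1}(w))\subset\Gamma$. Therefore $\pi$ identifies $W^\circ$ with an open subset of the domain of $f$, which proves the first assertion. Moreover, a class $c\in H^*(\wt W,\kk)$ and its Gysin image $\pi_*c\in H^*(W,\kk)$ have the same restriction to $W^\circ$. It thus suffices to bound from below the rank of the restriction map $H^*(\wt W,\kk)\to H^*(W^\circ,\kk)$.

Let $\mathcal K=R\wt f_*\kk$ and $K=\mathcal K|_{Q^\circ}$. The rank of $K$ is $b(F;\kk)$. Denote by $u$ the inclusion of $Q\setminus\Gamma$ in $Q$. By the two descriptions of $W^\circ$ we have $Ru_*u^*\mathcal K=Rj_*K$. The cone of the composition
$$u_!u^*\mathcal K\lra\mathcal K\lra Ru_*u^*\mathcal K=Rj_*K$$
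is the restriction of $Rj_*K$ to $\Gamma$. Hence every class of $H^*(W^\circ,\kk)=H^*(Q^\circ,K)$ in the kernel considered in Proposition \ref{kernel} comes from $H^*(Q,\mathcal K)=H^*(\wt W,\kk)$. The inequality follows from that proposition.
\end{proof}

\section{Mixed Hodge Structures and Integral Lattices}

We return to the notations of \ref{notation}, so that $n=10^9$. In the first four subsections, $W$ is a smooth variety with a fixed isomorphism of graded rings $H^*(W,\QQ)\cong R$. Nothing is assumed on its dimension or on its fundamental group.

\subsection{The mixed Hodge structure}

\begin{nada}\label{deligne}
We recall what we need from Deligne's theory. Let $Z$ be a smooth variety. A \textit{logarithmic form} on $Z$ is a global section of $\Omega^*_{\ov Z}(\log D)$, where $\ov Z$ is a smooth compactification whose boundary $D$ has normal crossings. This notion is independent of $\ov Z$ and is stable under pull-back by morphisms.
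\begin{enumerate}[(i)]
\item The weights of $H^k(Z,\QQ)$ lie between $k$ and $2k$ (\cite{DeHII}, 3.2.15).
\item Logarithmic forms are closed, and taking cohomology classes identifies the space of logarithmic $k$-forms with the part $F^kH^k(Z,\CC)$ of the Hodge filtration (\cite{DeHII}, 3.2.13 and 3.2.14).
\item The cup product is a morphism of mixed Hodge structures. Every mixed Hodge structure has a functorial bigrading $I^{p,q}$ over $\CC$, compatible with tensor products and splitting both filtrations. The conjugate of $I^{p,q}$ equals $I^{q,p}$ modulo lower weights (\cite{DeHII}, 1.2.11; see also \cite{PS}).
\end{enumerate}
\end{nada}

\begin{prop}\label{weights}
For all $k$, the mixed Hodge structure $H^k(W,\QQ)$ is pure of type $(k,k)$.
\end{prop}
\begin{proof}
The bigrading $I^{p,q}$ defines an action of $(\CC^*)^2$ on the algebra $R_\CC$. By Corollary \ref{torus} it extends to a bigrading of $E_\CC$ in which $V_{j,\CC}$ has a single bidegree $(p_j,q_j)\in\ZZ^2$. The nonzero subspace $A_j^2\subset H^2(W,\QQ)$ is rational and is contained in $I^{2p_j,2q_j}$. Hence $p_j=q_j$. By \ref{deligne}.(i) we have $2\leq4p_j\leq4$, so that $p_j=1$ for all $j$.
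\end{proof}

\begin{nada}\label{theta}
By \ref{deligne}.(ii) we obtain an isomorphism of $R_\CC$ with the algebra of all logarithmic forms on $W$. Let $\KK=\CC(W)$. By Proposition \ref{extension} this isomorphism extends to an injective morphism
$$\theta:E_\CC\lra\Omega^*_\KK$$
with values in closed forms. Note also that the class of a divisor of $W$ has weight two, and is therefore zero in $H^2(W,\QQ)$.
\end{nada}

\subsection{The map to a product of curves}

\begin{lem}\label{separated}
The morphism $\theta$ has separated variables. More precisely, the functions $x_j,y_j$ can be chosen so that the generators of the $j$-th factor satisfy $\theta(\alpha_i)\in\CC(x_j)\,dx_j$ and $\theta(\beta_i)\in\CC(y_j)\,dy_j$.
\end{lem}
\begin{proof}
Fix $j$. The forms $\theta(\alpha_i)$ are closed, linearly independent over $\CC$ and proportional over $\KK$. Write $\theta(\alpha_2)=h\,\theta(\alpha_1)$. Then $h$ is not constant and $dh\cdot\theta(\alpha_1)=0$. Hence $\theta(\alpha_i)=g_i\,dh$ with $dg_i\,dh=0$, and the $g_i$ belong to the algebraic closure of $\CC(h)$ in $\KK$. This is the function field of a smooth projective curve. A holomorphic $1$-form on that curve pulls back to a holomorphic $1$-form on a smooth compactification of $W$. Since $H^1(W,\CC)=0$, the curve has genus zero, and its function field is of the form $\CC(x_j)$. In the same way we obtain $y_j$. The eight functions are algebraically independent because $\theta(a_1a_2a_3a_4)\neq0$.

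Since $\delta\alpha_1\beta_1=0$, the form $\theta(\delta)$ is a $\KK$-linear combination of $dx_j$ and $dy_j$. Since $(\alpha_1-\beta_1)(\alpha_2-\beta_2)\neq0$, the forms $\theta(\alpha_i-\beta_i)$ for $i=1,2$ are a basis of $\Omega^1_{\KK_j}$. By \eqref{relations} their products with $\theta(\delta)$ lie in $\Omega^2_{\KK_j}$. Hence $\theta(\delta)\in\Omega^1_{\KK_j}$.
\end{proof}

\begin{nada}
Write $x=x_1$ and $y=y_1$, and consider the dominant rational map
$$f=(x,y):W\dashrightarrow Q=\PP^1\times\PP^1.$$
Choose a resolution $\wt f:\wt W\to Q$. Choose also a smooth compactification $\ov W$ of $\wt W$, whose boundary $D$ has simple normal crossings, on which $\wt f$ extends to a morphism $\ov f$. The forms of $\theta(R)$ are regular on $\wt W$ and have logarithmic poles along $D$.

We view $\theta(P)$ and $\theta(P')$ as spaces of rational $1$-forms on $\PP^1$. Let $S$ and $T$ be the finite sets of their poles, and let $C=\PP^1\setminus S$ and $C'=\PP^1\setminus T$. After a change of the coordinates $x$ and $y$ we may assume that $S$ and $T$ do not contain $\infty$.
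\end{nada}

\begin{lem}\label{poles}
The forms of $\theta(P)$ and $\theta(P')$ have only simple poles, and $|S|,|T|\geq n+1$. Every prime divisor of $\wt W$ lying over $Q\setminus(C\times C')$ is mapped by $\wt f$ to a point.
\end{lem}
\begin{proof}
Let $s\in S$, and let $a\in P$ be such that $\theta(a)$ has a pole of order $\rho\geq1$ at $s$. Let $G$ be a prime divisor of $\ov W$ on which $x=s$. At a general point of $G$ there is a local analytic equation $u$ of $G$ such that $x-s=u^\kappa$ with $\kappa\geq1$. Then
\begin{equation}\label{local}
\theta(a)=g(u)\,du,\quad\text{where $g$ has a pole of order }\kappa(\rho-1)+1.
\end{equation}
Assume that $y$ is not constant on $G$. Then $u$ and $y$ are part of a system of local coordinates, and for $0\neq a'\in P'$ the form $\theta(aa')$ has a pole of order $\kappa(\rho-1)+1$ along $G$. Since $aa'\in R$, it follows that $G\subset D$ and $\rho=1$.

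This proves the last assertion for divisors over $S$. Since $\ov f$ is surjective, some divisor $G$ of $\ov W$ dominates $\{s\}\times\PP^1$. Hence all the poles are simple, and $n=\dim P\leq|S|-1$. The same arguments apply to $T$.
\end{proof}

\begin{prop}\label{few}
The image of $\wt f$ has at most $2n+16$ points outside $C\times C'$.
\end{prop}
\begin{proof}
We first show that each of these points is the image of a prime divisor of $W$. By Lemma \ref{poles}, such a point is the image of a connected component $Z$ of a divisor $x^*(s)$ or $y^*(t)$ on $\wt W$, with $s\in S$ or $t\in T$. We take $Z$ with its multiplicities. A complete curve not contained in $Z$ has non-negative intersection with $Z$. A complete curve contained in $Z$ has the same intersection with $Z$ as with the whole fibre, which is zero. By the negativity lemma (\cite{KoMo}, Lemma 3.39), a nonzero effective $\pi$-nef divisor is not $\pi$-exceptional. Hence $Z$ contains the strict transform of a prime divisor of $W$.

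It remains to show that at most $2n+16$ prime divisors $G$ of $W$ lie over $Q\setminus(C\times C')$. Let $G$ be one of them, say with $x=s\in S$ on $G$, and let $a$ be as in \eqref{local}. For every $c\in R^+$, both $\theta(c)$ and $\theta(a)\theta(c)=\theta(ac)$ are regular on $W$. By \eqref{local}, the pull-back of $\theta(c)$ to the smooth locus of $G$ vanishes.

By \ref{theta} the class of $G$ is zero, so the residue map $H^1(W\setminus G,\QQ)\to\QQ(-1)$ is surjective. It is strict for the Hodge filtration. Hence there is a logarithmic $1$-form $\eta_G$ on $W\setminus G$ with nonzero residue along $G$. For $c\in R^+$, the product $\eta_G\theta(c)$ is a logarithmic form on $W\setminus G$ with no residue along $G$. It is therefore regular on $W$. It is a logarithmic form on $W$, since this can be checked at the general points of the boundary divisors. By \ref{theta} it belongs to $\theta(R_\CC)$.

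By Lemmas \ref{separated} and \ref{multipliers} we conclude that $\eta_G\in\theta(V_\CC)$. The forms $\eta_G$ are linearly independent, as their residues show. Hence their number is at most $\dim V=2n+16$.
\end{proof}

\subsection{The general fibre}

Denote by $F$ the general fibre of $\wt f$. Recall that $E'=A_2\otimes A_3\otimes A_4$.

\begin{lem}\label{restriction}
The forms of $\theta(E'_\CC)$ are regular over a dense open subset of $Q$, and their restriction to $F$ defines an injective map $E'_\CC\to H^*(F,\CC)$.
\end{lem}
\begin{proof}
For $c\in E'_\CC$ the form $\theta(a_1)\theta(c)$ is logarithmic, and $\theta(a_1)$ is the product of $dx\,dy$ by a nonzero rational function on $Q$. Hence, over a dense open subset of $Q$,
\begin{equation}\label{relative}
dx\,dy\cdot\theta(c)\ \text{ is a section of }\ \Omega^*_{\ov W}(\log D).
\end{equation}

Let $c$ have degree one, and let $G$ be a prime divisor of $\wt W$ which dominates $Q$. At a general point of $G$ take local coordinates $(u,x,y,\dots)$ with $G=\{u=0\}$. By \eqref{relative}, only the coefficients of $dx$ and $dy$ in $\theta(c)$ can have a pole along $G$. Since $\theta(c)$ is closed, their derivatives with respect to $u$ are derivatives of the coefficient of $du$, and are regular. Hence there is no pole along $G$. As $E'$ is generated in degree one, the first assertion follows.

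Near a general fibre $\ov F$, the map $\ov f$ is a submersion on $\ov W$ and on all the strata of $D$. Thus $dx$ and $dy$ span a subbundle of $\Omega^1_{\ov W}(\log D)$, and the quotient restricts to $\Omega^1_{\ov F}(\log(D\cap\ov F))$. By \eqref{relative}, the restriction of $\theta(c)$ to $F$ is a logarithmic form for all $c\in E'_\CC$. By Lemma \ref{separated}, $\theta(c)$ is the pull-back of a rational form by the map $(x_2,y_2,\dots,x_4,y_4)$, and this map is dominant on a component of $F$. Hence the restriction is nonzero for $c\neq0$. By \ref{deligne}.(ii), so is its cohomology class.
\end{proof}

\begin{prop}\label{fibre}
The fibre $F$ is contained in the domain of $f$, and the map $E'_\CC\to H^*(F,\CC)$ is an isomorphism. In particular $F$ is connected and $\chi(F)=8$. If $H^*(W,\ZZ)$ is torsion-free, so is $H_*(F,\ZZ)$.
\end{prop}
\begin{proof}
Let $e=44722$. Then $e^2\geq2n+16$ and $4e\leq n-1$. Choose subsets $S_0\subset S$ and $T_0\subset T$ with $n+1$ elements. By Proposition \ref{few} the hypothesis of Theorem \ref{inequality} is satisfied.

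Let $\kk$ be a field such that $b(W;\kk)=\dim R$. Since $\dim R\leq\dim E$, we obtain
$$b(F;\kk)\leq\frac{1728(n+1)(n+2)}{(n-1)^2-9en}<1729.$$
The last inequality is equivalent to $n^2-(15561e+8642)n>1727$, and it holds because $15561e+8642<7\cdot10^8$. On the other hand, Lemma \ref{restriction} gives $b(F;\kk)\geq b(F;\QQ)\geq1728$. Therefore
$$b(F;\kk)=b(F;\QQ)=\dim E'.$$
Taking $\kk=\QQ$ proves that the map is an isomorphism. If $H^*(W,\ZZ)$ is torsion-free we may take $\kk=\FF_p$ for every prime $p$, and the last assertion follows from the universal coefficient theorem.
\end{proof}

\subsection{Integral classes}

Let $W_1\subset W$ be the open subset on which $f$ is a morphism with values in $C\times C'$. In this subsection homology has integer coefficients.

\begin{lem}\label{cycles}
\begin{enumerate}[(1)]
\item The map $H_2(W_1)\to H_2(W)$ is surjective.
\item The cokernel of $f_*:H_2(W_1)\to H_2(C\times C')$ is annihilated by $8$.
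\item If $H^*(W,\ZZ)$ is torsion-free, then $f_*$ is surjective.
\end{enumerate}
\end{lem}
\begin{proof}
The group $H_2(W,W_1)$ is free on the components of codimension one of $W\setminus W_1$, and the map $H_2(W)\to H_2(W,W_1)$ is given by the intersection numbers with these components. They vanish by \ref{theta}. This proves (1).

Choose a dense Zariski open subset $O\subset C\times C'$ such that $W_O=\wt f^{-1}(O)$ is contained in $W_1$, the map $W_O\to O$ is a locally trivial fibration, and the forms of $\theta(E'_\CC)$ are regular on $W_O$.

The map $H_2(O)\to H_2(C\times C')$ is surjective. Indeed, the target is generated by the tori
$$\{|x-s|=\varepsilon^N,\ |y-t|=\varepsilon\},\qquad s\in S,\ t\in T,$$
where $N\geq1$ is arbitrary and $\varepsilon$ is small. Let $h$ be a nonzero polynomial in $x-s$ and $y-t$ which vanishes on the complement of $O$ near $(s,t)$. Give the variables the weights $N$ and $1$. For large $N$, the polynomial $h$ has a single monomial of least weight, so it has no zeros on the torus when $\varepsilon$ is small. It therefore suffices to prove (2) and (3) for the map $H_2(W_O)\to H_2(O)$.

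For a fibration whose base and fibre have the homotopy type of finite complexes, the transfer of Becker and Gottlieb \cite{BG} is a map from the homology of the base to that of the total space. Its composition with the projection is multiplication by the Euler characteristic of the fibre. Since $\chi(F)=8$, this proves (2).

By Proposition \ref{fibre}, $H^1(F,\CC)$ is spanned by restrictions of closed forms on $W_O$. Hence the kernel of $H_1(F)\to H_1(W_O)$ is a torsion group. Under the hypothesis of (3), $H_1(F)$ is torsion-free and this map is injective. The Serre spectral sequence gives an exact sequence
$$H_2(W_O)\lra H_2(O)\lra H_0(O,H_1(F))\lra H_1(W_O).$$
Its third term is a quotient of $H_1(F)$, so the last arrow is injective. Hence the first one is surjective.
\end{proof}

We say that a class in $H^2(W,\QQ)$ is \textit{integral} if it takes integer values on $H_2(W)$.

\begin{teo}\label{lattice}
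Let $W$ be a smooth variety with an isomorphism of graded rings $H^*(W,\QQ)\cong H^*(Y,\QQ)$, and let $\Lambda\subset P\otimes P'$ be the lattice of those classes which are integral on $W$. There are lattices $L\subset P$ and $L'\subset P'$ such that
$$L\otimes L'\subset\Lambda\subset\tfrac18\,L\otimes L'.$$
If $H^*(W,\ZZ)$ is torsion-free then $\Lambda=L\otimes L'$.
\end{teo}
\begin{proof}
By Lemma \ref{poles}, $\theta$ induces injective maps $\lambda:P_\CC\to H^1(C,\CC)$ and $\lambda':P'_\CC\to H^1(C',\CC)$. Let
$$\Phi=\lambda\otimes\lambda':(P\otimes P')_\CC\lra H^2(C\times C',\CC).$$
For $c\in P\otimes P'$, the restriction of $c$ to $W_1$ is $f^*\Phi(c)$, since both classes are represented by $\theta(c)$. By Lemma \ref{cycles}.(2), the class $\Phi(c)$ is rational. Thus $\lambda(a)\otimes\lambda'(a')$ is rational for all $a\in P$ and $a'\in P'$. After multiplying $\lambda$ by a nonzero scalar and $\lambda'$ by its inverse, we may assume that both maps are defined over $\QQ$.

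Let $L=\lambda^{-1}H^1(C,\ZZ)$ and $L'=\lambda'^{-1}H^1(C',\ZZ)$. Their images are direct summands of $H^1(C,\ZZ)$ and $H^1(C',\ZZ)$. Hence $c\in L\otimes L'$ if and only if $\Phi(c)$ takes integer values on $H_2(C\times C')$. By Lemma \ref{cycles}.(1), $c\in\Lambda$ if and only if $\Phi(c)$ takes integer values on $f_*H_2(W_1)$. The result follows from (2) and (3) of the same lemma.
\end{proof}

\subsection{Applications}

We now consider the spaces $X_m$ of Definition \ref{Xm}.

\begin{teo}\label{main}
Let $m\geq 2$. The space $X_m$ has the homotopy type of a formal simply connected finite complex. Its homology groups are isomorphic to those of $Y$, and the inclusion $Y\to X_m$ is an equivalence after inverting $m$. No smooth complex algebraic variety has the integral cohomology ring of $X_m$. In particular, $X_m$ is not homotopy equivalent to a smooth variety.

If $m$ does not divide $64$, no smooth variety has this cohomology ring even modulo torsion.
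\end{teo}
\begin{proof}
By Lemma \ref{Y}, the variety $Y$ has the homotopy type of a simply connected finite complex with torsion-free homology. The inclusion $Y\to X_m$ induces an isomorphism on $H_k$ for $k\neq2$, and
$$H_2(X_m,\ZZ)=H_2(Y,\ZZ)+\ZZ\cdot\xi/m.$$
Hence the homology groups are isomorphic, and the inclusion is a $\ZZ[1/m]$-equivalence of simply connected spaces. By Proposition \ref{weights}, $H^k(Y,\QQ)$ is pure of weight $2k$ for all $k$. A smooth variety with this property is formal \cite{Du}. Hence $X_m$ is formal.

Let $W$ be a smooth variety whose integral cohomology ring modulo torsion is isomorphic to $H^*(X_m,\ZZ)$. This gives an isomorphism $H^*(W,\QQ)\cong R$ for which
$$\Lambda=\Big\{\sum c_{il}\,\alpha_i\otimes\beta_l\ ;\ c_{il}\in\ZZ,\ c_{11}\in m\ZZ\Big\}.$$
Let $d=1$ if $H^*(W,\ZZ)$ is torsion-free, and $d=8$ otherwise. By Theorem \ref{lattice} there are lattices $L$ and $L'$ such that $L\otimes L'\subset\Lambda\subset d^{-1}L\otimes L'$.

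For a lattice $M$ and a nonzero vector $c\in M\otimes\QQ$, let $\nu_M(c)$ be the least positive rational number $\nu$ such that $\nu c\in M$. The quotients
$$\varepsilon_{il}=\nu_{L\otimes L'}(\alpha_i\otimes\beta_l)\big/\nu_\Lambda(\alpha_i\otimes\beta_l)$$
are integers dividing $d$. We have $\nu_{L\otimes L'}(\alpha_i\otimes\beta_l)=\nu_L(\alpha_i)\,\nu_{L'}(\beta_l)$, while $\nu_\Lambda(\alpha_i\otimes\beta_l)$ equals $m$ for $i=l=1$ and $1$ otherwise. Therefore
$$m\,\varepsilon_{11}\varepsilon_{22}=\varepsilon_{12}\varepsilon_{21},$$
and $m$ divides $d^2$.
\end{proof}

\begin{cor}
For every prime $p$ there is a simply connected finite complex which is not homotopy equivalent to any smooth variety, and which becomes equivalent to the smooth affine variety $Y$ after inverting $p$.
\end{cor}

\begin{rmk}
The value of $n$ has not been optimized. Its size matters only in Proposition \ref{fibre}, for the comparison of $n^2$ with an error term of order $n^{3/2}$. The proof depends on the presence of many logarithmic $2$-forms. It does not decide whether integral restrictions also exist for $2$-connected complexes, or within the rational homotopy type of a simply connected smooth projective variety.
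\end{rmk}

\end{document}
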